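# Universal conductivity of random networks of topological domain walls

Claude

*Autonomous unpublished manuscript*

**Abstract.** The sign changes of the mass of a two-dimensional Dirac operator form a network of one-way channels. Topology fixes the net current through each junction, but it does not fix the conductance of the network.

We compute this conductance at zero energy when the mass is an odd nondecreasing function of an isotropic Gaussian field of finite range. The disorder may be arbitrarily strong. First, we bound the sensitivity of steady currents to the mass by a constant independent of the mass and of the size of the sample. Second, we prove that these currents homogenize to those of the massless operator. Third, we show that ideal contacts create no boundary layer. It follows that the transmission eigenvalues of a large sample converge to those of clean graphene. In particular, the conductivity is exactly $e^2/\pi h$ and the Fano factor is $1/3$.

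## 1 Introduction

In gated twisted bilayer graphene, low-energy electrons travel along a network of walls separating insulating domains [19]. A basic model for one valley of such a network is the Dirac operator

$$H=D_x\sigma_1+D_y\sigma_2+m(x,y)\sigma_3,\qquad D=-i\nabla, \tag{1.1}$$

whose two insulating phases are $m>0$ and $m<0$. Bal, Cazeaux, Massatt and Quinn [5] proved that the net current through a junction of domain walls is quantized and stable. Their simulations of (1.1) also show that a small local change of $m$ can steer a wavepacket into any outgoing branch. This leaves open whether transport across a large disordered network has any universal value.

There is a precise prediction. For $m=0$, a short and wide sample has zero-energy conductivity $e^2/\pi h$ per valley and spin, and Fano factor $1/3$ [14, 23]. A weak random mass is marginally irrelevant in the perturbative renormalization group [11, 15, 20], so these values should survive weak disorder. Perturbation theory says nothing about well-formed domain walls, which lie in the regime of strong disorder. Bardarson, Medvedyeva, Tworzydło, Akhmerov and Beenakker [6] nevertheless found numerically that the conductivity stays close to $e^2/\pi h$ for a centered mass of any strength. We prove this universality for disorder of finite range.

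To our knowledge, the conductivity had not been determined rigorously at any fixed nonzero strength of the random mass. The closest results concern the related random-bond Ising model. Mahfouf [16] proved conformal invariance for disorder that vanishes with the mesh. The preprints [17] obtain SLE limits of interfaces for fixed but sufficiently weak two-valued disorder. For continuum operators, Bal [4] homogenizes fluctuations in regimes governed by the Born approximation.

We borrow several objects from the Ising model. The primitive of the square of a fermion is due to Smirnov [21], and its nonlinear equation in the massive case is used by Park [18]. The associated surfaces in Minkowski space are continuum versions of Chelkak's s-embeddings [8, 9], whose deformation under random couplings is studied in [16]. No theorem on the Ising model is used below.

Section 2 introduces the model and states the main result. In Section 3, we reduce the Dirac equation to a scalar equation and state its stability and homogenization. Section 4 treats the contacts. The proofs are given in the appendices.

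## 2 Random network model

We assume the following throughout.

**(H1)** The mass is $m=\Phi(\beta*\xi)$, where $\xi$ is Gaussian white noise on $\mathbb R^2$, the kernel $\beta\in C_c^\infty(\mathbb R^2)$ is radial and nonnegative, and $\Phi\in C^1(\mathbb R)$ is odd and nondecreasing with bounded derivative.

A linear $\Phi$ gives a Gaussian mass of arbitrary variance. A switch function from $-M$ to $M$ gives insulating domains separated by walls, as in [5, Section 4], with arbitrarily large gaps and arbitrarily sharp walls.

We use the two-terminal geometry of [23]. For $\psi=(\psi_1,\psi_2)$, let $\psi_\pm=\frac12(\psi_1\pm\psi_2)$ be the right-moving and left-moving amplitudes. We solve $H\psi=0$ in $(0,L)\times(0,W)$ with

$$\psi_-|_{y=0}=0,\qquad \psi_+|_{y=W}=0,\qquad \psi_+|_{x=0}=a,\qquad \psi_-|_{x=L}=0. \tag{2.1}$$

The first two conditions describe confinement by an infinite mass. The last two describe ideal leads, with a wave $a$ incident from the left. The *transmission operator* $Sa=\psi_+|_{x=L}$ is a contraction of $L^2(0,W)$; see Appendix C. Let $\tau_0\ge\tau_1\ge\cdots$ be the eigenvalues of $S^*S$. The conductance, in units of $e^2/h$, and the Fano factor are

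$$G=\sum_j\tau_j,\qquad F=G^{-1}\sum_j\tau_j(1-\tau_j).$$

Our main result is the following.

**Theorem 2.1.** *Assume (H1), fix $\ell>0$ and let $L=\ell W$. As $W\to\infty$,*

$$\sum_{j\ge0}\left|\tau_j-\frac1{\cosh^2\big(\pi(j+\frac12)\ell\big)}\right|\longrightarrow0\qquad\text{in probability}.$$

The proof is in Appendix C. The limit is deterministic and depends on neither $\Phi$ nor $\beta$.

**Corollary 2.2.** *With the inner limits taken in probability,*

$$\lim_{\ell\to0}\lim_{W\to\infty}\frac LW\,G=\frac1\pi,\qquad \lim_{\ell\to0}\lim_{W\to\infty}F=\frac13.$$

*Proof.* By Theorem 2.1, $\pi\ell G$ and $\pi\ell GF$ converge to Riemann sums for $\int_0^\infty\cosh^{-2}u\,du=1$ and $\int_0^\infty\cosh^{-2}u\tanh^2u\,du=\frac13$. ∎

## 3 Bulk homogenization

This section describes steady currents away from the contacts.

### 3.1 Stream functions

Write $z=x+iy$. Every solution of $H\psi=0$ is a complex combination of solutions $(f,\bar f)$, where

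$$\bar\partial f=\tfrac i2\,m\bar f. \tag{3.1}$$

If $f$ and $g$ solve (3.1), then $d(fg\,dz)=-2m\operatorname{Re}(\bar fg)\,dx\wedge dy$ is real. Hence

$$h_{fg}=\operatorname{Im}\int fg\,dz$$

is well defined up to a constant on simply connected domains, and $\Delta h_{fg}=2m\operatorname{Re}(\bar fg)$. The function $h_f=h_{ff}$ is a stream function for the current of $(f,\bar f)$. It solves

$$\Delta h=2m|\nabla h|. \tag{3.2}$$

We write $h_\Omega[\varphi]$ for the bounded solution of (3.2) in $\Omega$ with boundary values $\varphi$. Rescaling space by $L$ replaces $m$ by $m_L(z)=Lm(Lz)$.

### 3.2 Stability of stream functions

The first estimate is deterministic.

**Theorem 3.1.** *Let $\Omega$ be a disc or a square, let $m$ be any bounded mass, and let $h=h_\Omega[\varphi]$, where $0\le\varphi\le1$ is piecewise smooth and nonconstant. For $z\in\Omega$, the derivative of $h(z)$ with respect to $m$ in the direction $v$ is $-2\int\rho v$, where $\rho\ge0$ and*

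$$\|\rho\|_{L^2(\Omega)}\le C\,h(z)\log\frac e{h(z)}.$$

*The constant $C$ is absolute.*

The reason is geometric: $\int\rho^2$ is the area of a spacelike surface in Minkowski space, so it is at most the area of a planar projection. Gaussian concentration and the symmetry $m\to-m$ then lead to a Harnack inequality at all scales. For a disc $B$, we write $\lambda B$ for the concentric disc dilated by $\lambda$.

**Theorem 3.2.** *For every $\varepsilon>0$ there is $c>0$ such that, for each disc $B$ of any radius $r$, the following holds with probability at least $1-\varepsilon$. If $h:3B\to[0,1]$ is continuous, solves (3.2) where $h<1$, and equals $1$ on a continuum in $\overline{2B}$ of diameter at least $r$, then $h\ge c$ on $B$.*

### 3.3 Irrelevance of the disorder

**Theorem 3.3.** *Let $\Omega$ be a piecewise smooth Jordan domain and $\varphi\in C(\partial\Omega)$. As $L\to\infty$, the solution $h_\Omega[\varphi]$ with mass $m_L$ converges uniformly, in probability, to the harmonic extension of $\varphi$.*

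The proof is by contradiction. If the nonlinearity in (3.2) remains visible at infinitely many scales, the surface just mentioned bends at each of them. A Lipschitz graph cannot do so, except where it is almost lightlike and has almost no area. The mean sensitivity to the noise therefore vanishes. Solutions become deterministic, and the symmetry $m\to-m$ removes the nonlinearity. Theorems 3.1–3.3 are proved in Appendix B.

## 4 Contacts

The lead condition $\psi_-=0$ says that $f$ is real on a vertical line. By reflection, $f$ then solves (3.1) with the mass extended evenly across that line. The extended medium is not stationary and could have a macroscopic defect along the line. The next result excludes this.

**Theorem 4.1.** *Theorem 3.3 also holds for the masses $m_L(|x|,y)$.*

Theorems 3.3 and 4.1 yield coordinates in which the scattering problem (2.1) converges to the massless one. Both this deduction and Theorem 4.1 are proved in Appendix C.

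## 5 Conclusion

Scattering at a single junction is not protected, but the zero-energy transmission spectrum of a large random network is universal at every disorder strength.

The theorem concerns the $2\times2$ model (1.1), without valley coupling or electric potential. It does not cover the $4\times4$ bilayer model of [5]. Our setting differs from the simulations in [6], which use periodic lateral boundary conditions and a covariance with Gaussian tails. The proof gives no rate of convergence.

## A Deterministic tools and relevant notation

### A.1 Notation and functional setting

Masses are real and locally bounded on the plane. A *spinor* solves (3.1), and a *solution* solves (3.2). A *subsolution* is a continuous $w\ge0$ that solves (3.2) on $\{w>0\}$. The substitutions $f\to if$ and $h\to-h$ change $m$ into $-m$. The unit disc is $\mathbb D$.

Let $N(B,a)$ be the maximal number of subsolutions $0\le w\le1$ on $3B$ that have disjoint positivity sets and satisfy $\sup_Bw>a$. Set $N(B)=N(B,\frac13)$.

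We use three classical facts.

**(F1)** Differences of solutions, and the functions $h_{fg}$, solve equations $\Delta d=b\cdot\nabla d$ with $|b|\le2|m|$. Hence the maximum principles and Hopf's lemma hold, subsolutions obey comparison with solutions, and the Dirichlet problems below are uniquely solvable [12]. For bounded functions, finitely many boundary points may be disregarded.

**(F2)** A spinor is locally a holomorphic function times $e^\nu$, with $\nu$ Hölder continuous. Conversely, if $f_0$ is holomorphic in a disc or polygon, there is a spinor $f_0e^\nu$ with $\nu$ Hölder continuous on the closure and real on the boundary. This is the similarity principle [24].

**(F3)** Let $d$ be as in (F1) in a Jordan domain. Suppose its boundary values are *unimodal*: nonconstant, nondecreasing on one arc and nonincreasing on the complementary arc. Then $d$ has no critical point, and each interior level set is a single arc [2]. Indeed, $\{d>c\}$ and $\{d<c\}$ are connected by the maximum principle, whereas a critical point would be a saddle.

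We often use *Abel's inequality*, $|\int u\,dv|\le(2\sup|u|+\operatorname{TV}u)\sup|v|$, where TV denotes total variation.

### A.2 Frames

A *frame* is a pair of spinors with $\rho=\operatorname{Im}(\bar f_1f_2)>0$. We set

$$h_j=h_{f_j},\qquad k=h_{f_1f_2},\qquad T=k+\tfrac i2(h_1-h_2),\qquad t=\tfrac12(h_1+h_2).$$

For $m=0$, the frame $(1,i)$ has $T=z$ and $t=0$. A direct computation gives

$$|dT|^2-dt^2=\rho^2|dz|^2,\qquad dk\wedge dh_1=|f_1|^2\rho\,dx\wedge dy,\qquad dh_2\wedge dk=|f_2|^2\rho\,dx\wedge dy. \tag{A.1}$$

Thus $T$ is an orientation-preserving local diffeomorphism. Locally, $t$ is a function of $T$ with $|\nabla t|<1$, and

$$\rho^2\,dx\,dy=\sqrt{1-|\nabla t|^2}\;dA_T, \tag{A.2}$$

where $dA_T$ is area in the $T$-plane. Constant changes of frame in $GL_2^+(\mathbb R)$ act on $(T,t)$ by Lorentz similarities. They can rotate $T$, and they can make any plane of slope less than $1$ horizontal.

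Any spinor can be written as $g=u_1f_1+u_2f_2$ with $u_1,u_2$ real. Put $U=u_1+iu_2$ and $Y=h_{f_2g}+ih_{f_1g}$. Then

$$dY=U\,dT+i\bar U\,dt,\qquad dh_g=u_1^2dh_1+2u_1u_2dk+u_2^2dh_2=\operatorname{Im}(U^2dT)+|U|^2dt. \tag{A.3}$$

In particular, $\operatorname{Im}(b^2T)+|b|^2t$ is a solution for each $b\in\mathbb C$. The map $Y$ is locally quasiregular by (A.3). So is $U$, because $f_1\bar\partial u_1+f_2\bar\partial u_2=0$.

*Standard frames.* Let $\phi$ map a disc or polygon conformally onto a horizontal rectangle or strip of height one. By (F2), there are spinors $f_1=\sqrt{\phi'}e^{\nu_1}$ and $f_2=i\sqrt{\phi'}e^{\nu_2}$ with $\nu_j$ real on the boundary. A nontrivial real combination of them, divided by $\sqrt{\phi'}$, has boundary values in one quadrant. It has no zeros by the argument principle, so $(f_1,f_2)$ is a frame.

We normalize so that $h_1$ and $-h_2$ equal $0$ on the bottom and $1$ on the top. On vertical sides, $k$ is constant and $h_1,-h_2$ increase. On horizontal sides, $k$ increases, and it tends to $\pm\infty$ at the ends of a strip. Hence $T$ is a diffeomorphism onto a rectangle or strip of height one.

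Now let $Q$ be a polygon with two disjoint closed boundary arcs $I_1,I_2$. With $h_j=h_Q[1_{I_j}]$ and $\tilde h=h_Q[1_{I_1\cup I_2}]$, define

$$s(Q)=\sup_\gamma\inf_\gamma\tilde h,\qquad \kappa(Q)=\int_{I_2}\sqrt{|\nabla h_1||\nabla h_2|}\;|dz|,$$

where $\gamma$ ranges over paths in $Q$ joining the interiors of the two arcs.

**Lemma A.1.** *The functions $h_1,h_2$ come from a frame for which $T$ maps $Q$ diffeomorphically onto $(0,\kappa(Q))\times(-\frac12,\frac12)$. Moreover, $s(Q)\le4\kappa(Q)$.*

*Proof.* Each $h_j$ equals $h_{f_j}$, where $f_j$ is the first spinor of a standard frame. If $f_2=\lambda f_1$ at a point with $\lambda$ real, then $h_2-\lambda^2h_1$ has a critical point, contrary to (F3). So we have a frame, after a choice of sign.

In a conformal coordinate on $\mathbb D$, the product $f_1f_2$ has only inverse square root singularities, so $k$ is continuous on $\bar Q$. The form $f_1f_2\,dz$ is imaginary on $I_1\cup I_2$ and real on the other two arcs. Thus $k$ equals $0$ and $\kappa(Q)$ on those two arcs. By (F3), each level set of $\operatorname{Im}T$ is one arc joining them, and $k$ is strictly monotone along it. This proves the first claim.

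On the arc $\{h_1=h_2\}$ we have $|dt|\le|dk|$, and $t\to0$ at its ends. Hence $t\le\kappa(Q)$ there. Comparison gives $\tilde h\le h_{f_1+f_2}=2t+2k\le4\kappa(Q)$ on this arc, which separates $I_1$ from $I_2$. ∎

**Lemma A.2.** *There is an absolute constant $M$ with the following property. Let a frame be defined near a closed Lipschitz quadrilateral $P$, with $|h_1|,|h_2|\le1$. Suppose that on $\partial P$ the function $k$ is within $1$ of a continuous function $k_0$, which equals $-3M$ and $3M$ on two opposite sides (the ends) and is monotone on the other two. Then there is a subsolution $0\le w\le1$ on $P$ that vanishes near the ends and exceeds $\frac13$ on an arc joining the other two sides.*

*Proof.* The equation for $U$ reads $\nabla u_2=-(f_1/f_2)\nabla u_1$, with gradients viewed as complex numbers. Thus $u_1$ solves a uniformly elliptic equation in divergence form, and $u_2$ is its conjugate.

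Solve this equation with $u_1=1$ on $\{k_0\le-M\}$, with $u_1=-1$ on $\{k_0\ge M\}$, and with zero conormal derivative on the two remaining arcs. By Stoïlow factorization [3], $U$ is a homeomorphism onto a rectangle, which we take to be $[-1,1]\times[1,1+\Lambda]$. The form $u_1dh_1+u_2dk$ is closed, so

$$2(M-1)\Lambda\le\Big|\oint k\,du_2\Big|=\Big|\oint h_1\,du_1\Big|\le4.$$

Hence $\Lambda\le1$ if $M\ge3$.

Let $g=u_1f_1+u_2f_2$ and $\gamma=\{u_1=0\}$. By (A.3) and Abel's inequality, we may normalize so that $|h_g|\le C$ on $\gamma$. Likewise, increments of $h_g$ along $\partial P$ equal $2\int u_1u_2\,dk_0+O(1)$. When we move from $\gamma$ towards either end, $u_1dk_0\le0$, and $2\int u_1u_2\,dk_0$ decreases by at least $4M$ in total. Thus $h_g\le C$ on $\partial P$, hence in $P$, and $h_g\le C-4M$ on the ends. Take $w=(h_g+2M)_+/(2M+C)$ with $M$ large. ∎

Here is the form in which we mostly use this lemma. Suppose $T$ maps $\Omega$ diffeomorphically onto a horizontal rectangle, half-strip or strip, and $|h_1|,|h_2|\le1$. Cover a segment $\gamma\subset\bar\Omega$ by discs $B$ such that $T(3B\cap\Omega)$ stays away from the horizontal sides. Then

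$$\operatorname{osc}_\gamma k\le C+C\sum_BN(B). \tag{A.4}$$

To see this, apply Lemma A.2 to the preimages of disjoint rectangles of width $6M$ and almost full height, and extend the subsolutions by zero.

### A.3 Flat frames

We say that a sequence $(m_n)$ *homogenizes* in an open set if the following hold there, for both signs $\pm m_n$.

* **(a)** Locally uniform limits of solutions, on any open subset, are harmonic.
* **(b)** Let $0\le w_n\le1$ be subsolutions in a disc centered at $p$. If they vanish on continua joining points $p_n\to p$ to the boundary of the disc, then $w_n(p_n')\to0$ whenever $p_n'\to p$.

These properties are local. Applying (b) to $(h_n-h_n(p))_\pm$ shows that bounded solutions have locally uniformly convergent subsequences. Property (b) also gives convergence up to the boundary at each point where the boundary data converge continuously. Hence solutions of Dirichlet problems converge to harmonic extensions. This remains true for Jordan domains whose parametrized boundaries converge uniformly.

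We need the following observation, in the spirit of [13].

**Lemma A.3.** *Let $u$ be bounded and upper semicontinuous. Suppose that, for each harmonic polynomial $P$ of degree at most two, $u-P$ has no strict local maximum at a point where $\nabla P\ne0$. Then $u$ is subharmonic.*

*Proof.* Otherwise $u-\varphi$ has a strict local maximum for some quadratic $\varphi$ with $\Delta\varphi<0$ and invertible Hessian $A$. Add a small linear function to $\varphi$. By hypothesis, the new maximum is attained at the critical point of the new quadratic. These critical points fill a neighborhood, in which therefore $u(z')-u(z)\le\frac12A(z'-z)\cdot(z'-z)$ for all $z,z'$. So $u$ is constant there and $A\ge0$, a contradiction. ∎

Call a sequence of frames *flat over* an open set $V$ if $T_n$ maps a domain diffeomorphically onto $V$ and $t_n\circ T_n^{-1}\to0$ locally uniformly.

**Lemma A.4.** *Let frames for $(m_n)$ be flat over $V$, and use $T_n$ as the coordinate.*

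1. *If the maps $Y_n$ of spinors $g_n$ are locally bounded, a subsequence converges locally uniformly to a holomorphic $Y$. Along it, $U_n\to Y'$ and $h_{g_n}\to\operatorname{Im}\int(Y')^2dT$ locally uniformly.*
2. *A function holomorphic near a closed disc in $V$ is such a limit in the open disc.*
3. *The sequence homogenizes in this coordinate. Moreover, for each $\varepsilon$ there is a universal $K$ such that, for any closed annulus in $V$ with ratio of radii $K$ and all large $n$, every subsolution $0\le w\le1$ vanishing on a continuum that crosses the annulus is at most $\varepsilon$ on its middle circle.*

*Proof.* (1) For $b\in\mathbb C$, the map $Y_n^b=Y_n-bT-i\bar bt_n$ belongs to the spinor with coefficient $U_n-b$. If $b=U_n(p)$, that spinor vanishes at $p$. By (F2), $Y_n^b$ is then constant or has local degree at least two at $p$. All its local degrees are positive, so $Y_n^b-Y_n^b(p)$ cannot wind exactly once along a circle around $p$.

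On a circle of radius $r$, it does wind once if $|b|>4\sup|Y_n|/r$ and $n$ is large. Thus $U_n$ is locally bounded, and $Y_n$ is locally uniformly Lipschitz. Let $Y$ be a limit. Weak continuity of Jacobians gives $|\bar\partial Y|\le|\partial Y-b|$ almost everywhere, for all rational $b$. So $Y$ is holomorphic.

If $p_n\to p$ and $U_n(p_n)\to b\ne Y'(p)$, then $Y-bT$ is injective near $p$, and we again obtain winding number one. Hence $U_n\to Y'$ locally uniformly. The convergence of $h_{g_n}$ follows from (A.3), since $dt_n$ is bounded and tends weakly to zero.

(2) The map $Z_n=k+ih_1=T+it_n$ is injective on convex sets and tends to the identity. In the coordinate $Z_n$, solve in the given disc the linear equation

$$\Delta d=2m_n\frac{\nabla h_1}{|\nabla h_1|}\cdot\nabla d, \tag{A.5}$$

written here in the variable $z$, with boundary values $\operatorname{Im}Y(Z_n)$. Then $g_n=2i\,\partial d/f_1$ is a spinor, and $d=h_{f_1g_n}$ has $Z_n$-gradient $(u_2,u_1)$.

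Affine functions of $Z_n$ solve (A.5). They provide barriers of bounded slope at each boundary point, so $U_n$ is bounded on the boundary. It is bounded inside by the maximum principle. By (1), $Y_n\to Y$ after adding real constants.

(3) Near a point where its gradient is nonzero, a harmonic function has the form $\operatorname{Im}\int(Y')^2dT$, and is thus a limit of solutions. By comparison and Lemma A.3, the upper limit $\bar w(p)=\sup_{p_n\to p}\limsup w_n(p_n)$ of bounded subsolutions is subharmonic. The frames $(if_1,if_2)$ give the same for $-m_n$. This proves (a).

Next let $0\le w_n\le1$ vanish on continua crossing $\{r/2<|T-q|<2r\}$. Pass to a subsequence and apply a similarity whose ratio is a small fixed multiple of $r$. Then $[0,5]\times[0,1]$ lies well inside the annulus, and the continua cross it vertically within $\{x\le2\}$.

To the right of the continua, compare $1-w_n$ with solutions approximating $e^{-\pi x}\sin\pi y-2e^{-5\pi}$. We get $1-\bar w\ge c$ on a disc of radius $cr$. Since $1-\bar w$ is nonnegative and superharmonic, $\bar w\le1-c'$ on $\{|T-q|=r\}$, with $c'$ absolute. Iteration gives the annulus estimate and (b). ∎

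## B Proofs from Section 3

### B.1 Proof of Theorem 3.1

Let $h$ be a nonconstant solution with values in $[0,1]$ in a bounded simply connected domain $\Omega$. Its critical points are isolated. Let $\Gamma\ge0$ be the Green function, evaluated at $z$, of

$$\mathcal L=\Delta-2m\frac{\nabla h}{|\nabla h|}\cdot\nabla.$$

**Lemma B.1.** *We have $\int\Gamma^j|\nabla h|^2\le C$ for $j=1,2,3$, with $C$ absolute.*

*Proof.* By exhaustion and Fatou's lemma, we may assume that $\Omega$ is smooth, that $h\in C^1(\bar\Omega)$, and that a regular level arc $\gamma$ of $h$ joins $z$ transversally to a point $e\in\partial\Omega$. Subtract a constant so that $h(z)=0$. Since $\mathcal Lh=0$, Green's formula for $h^2$ and for $h_+$ gives

$$\int_\Omega\Gamma|\nabla h|^2\le\tfrac12,\qquad \int_\gamma\Gamma|\nabla h|\,|dz|\le1. \tag{B.1}$$

The adjoint equation for $\Gamma$ says that

$$d\chi=-*d\Gamma-2m\Gamma\,\frac{*dh}{|\nabla h|}$$

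defines a function $\chi$ on $\Omega\setminus\gamma$. It jumps by one across $\gamma$ and increases from $0$ to $1$ along $\partial\Omega$.

Put $\zeta=\chi+i\Gamma$ and $f^2=2i\partial h$. Then $\bar\partial\zeta=m\Gamma\bar f/f$, which means that $g=f\zeta$ is locally a spinor wherever $f\ne0$. The functions $k=h_{fg}$ and $h_g$ involve only $f^2$, so they are defined on $\Omega\setminus\gamma$. We normalize them to vanish at $z$. By (A.1) and Stokes' theorem,

$$\int_\Omega|\zeta|^2\,\Gamma|\nabla h|^2=-\oint_{\partial(\Omega\setminus\gamma)}k\,dh_g. \tag{B.2}$$

On the two sides of $\gamma$, the values of $k$ agree and those of $h_g$ differ by $2k$. Their total contribution is $\pm k(e)^2$, and $|k(e)|\le1$ by (B.1).

On $\partial\Omega$ we have $dk=\chi\,dh$ and $dh_g=\chi^2dh$. Thus $k=\chi h+a$, where $a=k(e)-\int h\,d\chi$ has total variation at most one. The contribution is

$$\int\chi^3\,d(h^2/2)+\int a\chi^2\,dh,$$

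which is bounded by Abel's inequality. So (B.2) is bounded, which gives the case $j=3$. The case $j=2$ follows by Cauchy–Schwarz. ∎

*Proof of Theorem 3.1.* The function $h$ differs from the harmonic extension of $\varphi$ by an element of $W^{2,p}$, $1<p<2$. Taking difference quotients shows that the derivative $\dot h$ is continuous on $\bar\Omega$, vanishes on $\partial\Omega$, and solves $\mathcal L\dot h=2v|\nabla h|$. This gives the formula, with $\rho=\Gamma|\nabla h|$.

Let $A(\lambda)=\sup\{|\dot h|:h\le\lambda\}$. Lemma B.1 gives $A(1)\le C\|v\|_2$. The components of $\{h<2\lambda\}$ are simply connected by the maximum principle. Applying Lemma B.1 there, and using $\mathcal Lh=0$, we find

$$|\dot h|\le C\lambda\|v\|_2+A(2\lambda)\frac h{2\lambda}.$$

Hence $A(\lambda)/\lambda\le C\|v\|_2+A(2\lambda)/(2\lambda)$. Iteration completes the proof. ∎

### B.2 Proof of Theorem 3.2

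From now on, constants may depend on $\Phi$ and $\beta$. Squares have any orientation and come with a marked pair of opposite sides. A *crossing* is a path in the square joining those sides.

**Lemma B.2.** *For every square $Q$, we have $\mathbb E\log(1/s(Q))\le C$. Let $n(Q,\theta)$ be the maximal number of subsolutions $0\le w\le1$ on $Q$, with disjoint positivity sets, each at least $\theta$ on a crossing. Then $\mathbb E\,n(Q,\theta)\le C/\theta$.*

*Proof.* By planar duality, $1-s(Q)$ is the value of $s$ for the other pair of sides and the mass $-m$. So $s(Q)$ and $1-s(Q)$ have the same law. By Theorem 3.1, $\log\log(e/s(Q))$ is a Lipschitz function of $\xi$ under shifts in $L^2$, with a constant independent of $Q$. It therefore has Gaussian tails about its median $\log\log2e$ [7]. This proves the first claim.

Order the crossings of $n$ such subsolutions as $\gamma_1,\dots,\gamma_n$. Suppose $\tilde h\ge c$ on $\gamma_i$ and $\gamma_j$. Comparison with $c+(1-c)w$ between these paths gives $\tilde h\ge c+(1-c)\theta$ on all intermediate crossings. Starting from $c=0$, we obtain $1-s(Q)\le(1-\theta)^{\lfloor(n-1)/2\rfloor}$. This proves the second claim. ∎

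A long path need not cross any square from a given finite family. The next lemma shows that it must then be very tortuous. Multiscale counts of this kind go back to [1].

**Lemma B.3.** *For each $J$ and each disc $B$ of radius $r$, there is a family $\mathcal Q_J$ of $C_J$ squares in $3B$ with the following property. Any path in $\frac52B$ of diameter at least $r/10$ either contains $256^J$ nonoverlapping subpaths of diameter at least $4^{-J}r/10$, or contains a crossing of some $Q\in\mathcal Q_J$ that stays at distance $c\operatorname{diam}Q$ from the unmarked sides.*

*Proof.* Fix $\eta>0$ with $(1-\eta)^{512}\ge0.999$. A path of diameter at least $d$ has a subpath $\gamma_0$ of diameter $d$ with endpoints $(0,0)$ and $(d,0)$, in suitable coordinates. Let $\gamma_{i+1}$ be a subpath of $\gamma_i$ joining its extreme points in the $y$ direction if $i$ is even, and in the $x$ direction if $i$ is odd.

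Suppose that, at some step $i<512$, the new extent is less than $1-\eta$ times the previous one. At the first such step, $\gamma_i$ crosses lengthwise a rectangle of length comparable to $d$ and aspect ratio $1-\eta$. It then crosses, with a margin, a square from a sufficiently fine finite net.

Otherwise all extents are at least $0.999d$. Every point of $\gamma_0$ is within $d$ of both its endpoints. So for even $i$, both endpoints of $\gamma_i$ satisfy $|y|\le0.05d$, whereas one endpoint of $\gamma_{i+1}$ satisfies $|y|\ge0.49d$. One of the two pieces of $\gamma_i\setminus\gamma_{i+1}$ therefore has diameter at least $d/4$. This gives $256$ subpaths. Start with $d=r/10$ and repeat $J$ times. ∎

We also need to shorten paths. Put $K=100\cdot4^J$, and cover $\frac52B$ by $C16^J$ discs $b$ of radius $r/K$. Let $\gamma$ be a path in $2.1B$ that lies in an open set $O$ and has endpoints at least $r/10$ apart. Let $n_b$ be the number of components of $O\cap3b$ that meet $\gamma\cap b$.

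From the current point of $\gamma$, in some $b$, move within its component of $O\cap3b$ to the last point of $\gamma$ in that component and in $\overline{2b}$. Repeat until the endpoint is reached. No pair of a disc and a component is used twice. We obtain a path in $O$ made of at most $\sum_bn_b$ pieces of diameter at most $6r/K$. By Lemma B.3,

$$\sum_bn_b<256^J\quad\Longrightarrow\quad O\text{ contains a crossing, with margin, of some }Q\in\mathcal Q_J. \tag{B.3}$$

**Proposition B.4.** *We have $\mathbb E N(B)\le C$ for every disc $B$.*

*Proof.* Each subsolution counted by $N(B,a)$ exceeds $a$ on a path from $B$ to $\partial(2B)$. Apply (B.3) to this path, with $O=\{w>\theta\}$. The restriction of $w-\theta$ to each component counted by $n_b$, extended by zero, is a subsolution on $3b$. Hence

$$N(B,a)\le\sum_{Q\in\mathcal Q_J}n(Q,\theta)+256^{-J}\sum_bN(b,a-\theta).$$

Let $\bar N(r,a)$ be the expectation for radius $r$. For a large fixed $J$, Lemma B.2 gives

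$$\bar N(r,a)\le C/\theta+\tfrac14\bar N(r/K,a-\theta).$$

Iterate from $a=\frac13$, with $\theta_i=2^{-i}/12$, until the radius is at most one. For such radii, the local maximum principle [12] shows that each positivity set has area at least $cr^2(1+\|m\|_{L^\infty(3B)})^{-2}$. So $\bar N(r,\frac16)\le C$ for $r\le1$. Since $\sum_i4^{-i}/\theta_i<\infty$, the result follows. ∎

*Proof of Theorem 3.2.* Suppose $h<c$ somewhere in $B$. By the minimum principle, $h<c$ on a path from that point to $\partial(2B)$. Let $c<\lambda<\frac18$. The level $\{h=3\lambda\}$ separates two continua of diameter at least $r$, so it contains a continuum of diameter at least $r/10$. Hence $\{2\lambda<h<4\lambda\}$ contains a path $\gamma$ to which (B.3) applies. We take $O=\{\lambda<h<8\lambda\}$.

We first bound $n_b$ independently of $h$ and $\lambda$. Each component counted by $n_b$ contains a strand of $\gamma$ crossing $2b\setminus b$. Two consecutive strands are separated by a continuum that crosses this annulus and lies in $\{h\le\lambda\}$ or in $\{h\ge8\lambda\}$.

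If at least half of these continua are of the first kind, restrict $(1-h/2\lambda)_+$ to the sectors between strands. Otherwise, restrict $(1-h/8\lambda)_+$ to the sectors between continua of the second kind. In both cases we get at least $n_b/2-1$ disjoint subsolutions for $-m$, each at least $\frac12$ somewhere on $\partial(\frac32b)$. Thus $n_b\le2+2\sum_{b'}N(b')$, where the sum runs over a bounded number of small discs and $N$ refers to $-m$.

By Proposition B.4, the sum of these bounds has expectation at most $C16^J$. Fix $J$ so that it is less than $256^J$ with probability at least $1-\varepsilon/2$.

Take $\lambda=\delta^i$ for $1\le i\le C_J+1$, and let $c=\delta^{C_J+2}$. Two of the resulting paths cross the same square $Q$. Orient $Q$ so that they are horizontal, with the path of smaller $\lambda$ below the other. We may take the upper path to be a simple polygonal line. Let $Q^*$ be the part of $Q$ below it, and let $R$ be a rectangular margin of fixed aspect ratio along the bottom side. In $Q$, $Q^*$ and $R$, now let $I_1$ be the top and $I_2$ the bottom.

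Comparison with $h$ gives $h_1^{Q^*}\le8\delta$ on the lower path, and hence $h_1^{Q^*}\le8\delta h_1^R$ in $R$. Also $h_2^R\le h_2^{Q^*}\le1$. Comparing normal derivatives on $I_2$ and using Lemma A.1, we obtain

$$s(Q)\le s(Q^*)\le4\kappa(Q^*)\le4\sqrt{8\delta}\,\kappa(R).$$

By (A.4) and Proposition B.4, $\mathbb E\kappa(R)\le C$. By Lemma B.2, if $\delta$ is small, the probability that this inequality holds for some square of $\mathcal Q_J$ is at most $\varepsilon/2$. ∎

### B.3 Tame families

A family of masses is *tame* if the following hold uniformly over the family, for both signs of the mass.

* **(T1)** For each rational disc $B$, the number $N(B)$ is bounded.
* **(T2)** For each rational disc, the conclusion of Theorem 3.2 holds with some $c>0$.
* **(T3)** For all $R,\varepsilon$ there is $\delta$ such that, if $|p|\le R$ and a subsolution $0\le w\le1$ in $B(p,\varepsilon)$ vanishes on a continuum joining $B(p,\delta)$ to $\partial B(p,\varepsilon)$, then $w\le\varepsilon$ on $B(p,\delta)$.

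Property (T2) gives Harnack's inequality, and hence the strong maximum principle for limits of solutions. Property (T3) gives (b) and the equicontinuity of bounded solutions, up to the boundary for equicontinuous data.

For each $\eta>0$, some tame family contains $m_L$ with probability at least $1-\eta$ for every $L\ge1$. Only (T3) remains to be checked.

Call an annulus $\{r<|z-p|<2r\}$ good if Theorem 3.2 holds, with a small fixed $c$, on a chain of discs along $\{|z-p|=\frac32r\}$. A good annulus reduces the supremum of $w$ by a fixed factor. For large $L$, the annuli with $r=4^{-j}\varepsilon$, $1\le j\le J$, are independent, and each is bad with an arbitrarily small probability $p_0$. The probability that half of them are bad is at most $(2\sqrt{p_0})^J$. A union bound over $C16^J$ grid points gives (T3). For $L$ in a bounded range, (T3) is the classical estimate for bounded drifts.

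By Skorokhod's theorem, every sequence $L_n\to\infty$ therefore has a subsequence that can be realized so that $(m_{L_n})$ is almost surely tame. We can also arrange that countably many further tight quantities converge almost surely. We use such realizations without further comment.

**Lemma B.5.** *Let $(m_n)$ be tame, with frames flat over $V$. For all $R,\delta$ there is $K$, depending only on these and on the tame family, such that the following holds whenever $\bar B(q,Kr)\subset V$ and $n$ is large. If $T_n^{-1}(\bar B(q,r))$ contains a continuum of diameter $\delta$ in $B(0,R)$, then $B(0,R)\subset T_n^{-1}(B(q,Kr))$.*

*Proof.* Suppose $z_3\in B(0,R)$ is not in the last set. Choose $z_1,z_2$ on the continuum, and a ray from $z_2$ that stays at distance $c\delta$ from $z_1$ and $z_3$. Take a large disc containing $B(0,2R)$ and $T_n^{-1}(\bar B(q,Kr))$, and slit it along the ray.

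Solve (3.2) there with continuous data in $[0,1]$, equal to $1$ on $T_n^{-1}(B(q,K^{1/3}r))$ and to $0$ outside $T_n^{-1}(B(q,K^{2/3}r))$. The ray crosses both the inner and the outer annulus. By Lemma A.4(3) and the maximum principle, $h(z_1)$ is close to $1$ and $h(z_3)$ is close to $0$ when $K$ is large. This contradicts Harnack's inequality. ∎

Call boundary data on a circle *admissible* if they are smooth and unimodal, have range $[0,1]$, and have nonzero derivative where their value is in $(0,1)$. Fix admissible $\varphi$ and $z\in\mathbb D$. Let $\Psi(m)=h_{\mathbb D}[\varphi](z)$, and let $\Psi'(m)$ be the same quantity translated to $B(3,1)$.

**Lemma B.6.** *Given a tame family and $\delta>0$, there is $K$ such that, for each $\alpha>0$, the following holds for all small $\varepsilon$. Let $m$ belong to the family. Suppose that a frame maps a neighborhood of $0$ diffeomorphically onto $B(0,1/\varepsilon)$, with $T(0)=0$, and that $t$ is within $\varepsilon$ of an affine function of $T$ of slope at most $1-\delta^2$. Suppose also that $T^{-1}(\bar{\mathbb D})$ meets $\partial\mathbb D$. Then:*

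1. *The neighborhood contains $\bar{\mathbb D}$, and $\max_{\bar{\mathbb D}}|T|\le K$.*
2. *If $\max_{\bar{\mathbb D}}|T|\ge\frac12$, then $|\Psi'(m)-\Psi'(-m)|\le\alpha$.*

*Proof.* Consider a sequence with $\varepsilon_n\to0$. Changes of frame from a compact set, depending on $\delta$, make the approximating planes horizontal. The new maps $T_n$ remain injective, because all chords of the graph of $t$ are spacelike. So the new frames are flat over every bounded disc. Lemma B.5 gives (1), and shows that $T_n$ is eventually defined and bounded on each compact set.

Linear functions of $T_n$ are solutions up to $o(1)$, by (A.3). A subsequence thus converges locally uniformly to a map $T$, which is nonconstant in case (2). Lemma B.5 with small $r$ shows that $T$ is injective. By Lemma A.4(3), $\Psi'(m_n)$ and $\Psi'(-m_n)$ converge to the value of the same harmonic function in $T(B(3,1))$. ∎

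**Lemma B.7.** *Let $(m_n)$ be tame. Let frames on a domain $\Omega$ be such that each $T_n$ is a diffeomorphism onto a convex set, with $T_n\to T$ and $t_n\to0$ locally uniformly. Suppose that, on some open set, $\operatorname{Im}T$ increases strictly in an open cone of directions. Then the frames are flat over some disc $V\subset T(\Omega)$, and $T$ is a homeomorphism from $T^{-1}(V)$ onto $V$. If $(m_n)$ homogenizes in $\Omega$, then $T$ is holomorphic.*

*Proof.* There is a curvilinear box foliated by level sets of $\operatorname{Im}T$, all Lipschitz graphs. If $\operatorname{Re}T$ is nonconstant on one of them, then $T(\Omega)$ contains a disc, by the intermediate value theorem.

Otherwise $\operatorname{Re}T$ is a function of $\operatorname{Im}T$ in the box. That function is affine, because every linear function of $T$ obeys the strong maximum principle. After a rotation of the frames, $h_1$ and $h_2$ tend to constants in the box, while $k$ tends to a strictly monotone function of the level. Cut the box along level sets into any fixed number of pieces, rescale the frames, and apply Lemma A.2 to each piece. This contradicts (T1).

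So $T(\Omega)$ contains a disc $V$. After shrinking it, convexity gives $V\subset T_n(\Omega)$ for large $n$. Since $t_n\circ T_n^{-1}$ is $1$-Lipschitz, it tends to zero on $V$. Lemma B.5 gives the injectivity of $T$ on $T^{-1}(V)$.

If $(m_n)$ homogenizes, then $T$ is harmonic in $\Omega$. By Lemma A.4, $T^2$ is also harmonic on an open subset, so $\partial T\,\bar\partial T=0$ there. As $T$ preserves orientation, it is holomorphic. ∎

### B.4 Proof of Theorem 3.3

**Proposition B.8.** *The variance of $\Psi(m_L)$ tends to zero as $L\to\infty$.*

*Proof.* We work in unscaled variables on $B(0,L)$. Write $h$ for the solution, $\Psi=\Psi(m_L)$ and $\Psi^-=\Psi(-m_L)$.

*Step 1: reduction to the mean sensitivity.* By Theorem 3.1, the Malliavin derivative

$$\nabla_\xi\Psi=-2\beta*\big(\Phi'(\beta*\xi)\,\rho\big)$$

is nonpositive and bounded in $L^2(\mathbb R^2)$. We use Talagrand's argument [22]. Let $P_u$ be the Ornstein–Uhlenbeck semigroup. Then

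$$\operatorname{Var}\Psi=\int_0^\infty e^{-u}\,\mathbb E\|P_{u/2}\nabla_\xi\Psi\|_2^2\,du\le C\int_0^\infty e^{-u}\,\|\mathbb E\nabla_\xi\Psi\|_2^{2\tanh(u/2)}\,du. \tag{B.4}$$

The inequality uses hypercontractivity [7], interpolation between first and second moments, the sign of $\nabla_\xi\Psi$, and Hölder's inequality in space.

The first Wiener chaos is odd in $\xi$, so $2\|\mathbb E\nabla_\xi\Psi\|_2\le(\mathbb E|\Psi-\Psi^-|^2)^{1/2}$. It therefore suffices to prove that $\Psi-\Psi^-\to0$ in probability. Suppose instead that

$$\mathbb P(|\Psi-\Psi^-|>\alpha)\ge2\alpha\quad\text{along an unbounded sequence of scales}. \tag{B.5}$$

We will show that $\|\mathbb E\rho\|_2\to0$. By (B.4), $\Psi$ and $\Psi^-$ then concentrate at their common mean, contradicting (B.5).

*Step 2: most of the area lies at flat points.* This step is deterministic. By (F3), $h$ has no critical points. The level arc through the pole divides the disc into two halves. On each half, the pair $(f,g)$ from Lemma B.1 is a frame whose density is $\rho=\Gamma|\nabla h|$. Its total area in the $T$-plane, counted with multiplicity, is bounded by (B.1) and (B.2).

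Since $k$ is monotone on level arcs, the map $Z=k+ih=T+it$ is injective on each half. Since $dk=\chi\,dh$ on the circle, its image lies between two $1$-Lipschitz graphs over the $h$-axis. Call $p$ a *core point* if $Z(p)$ is at distance at least $\varepsilon_0$ from the boundary of this image. The other points have $Z$-area at most $C\varepsilon_0$. By (A.1) and Lemma B.1,

$$\int_{\text{not core}}\rho^2\,dx\,dy=\int_{\text{not core}}\Gamma\,dk\,dh\le C\sqrt{\varepsilon_0}.$$

As $|dZ|\le2|dT|$, the local inverse of $T$ at a core point extends to $B(T(p),\varepsilon_0/2)$. On this disc $t$ is $1$-Lipschitz. By the area bound, the core is covered by a number of such charts that depends only on $\varepsilon_0$.

Let $\varepsilon\le\delta^2/2$. Call a dyadic $r\le\varepsilon\varepsilon_0/100$ a *flat scale* at $p$ if $t$ is within $\varepsilon r$ of an affine function on $B(T(p),r/\varepsilon)$. We discard three further sets.

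* The points where $|\nabla t|>1-\delta$. By (A.2), they contribute at most $C\sqrt\delta$ to $\int\rho^2$.
* The remaining points having a flat scale of slope greater than $1-\delta^2$. On the corresponding disc, $1-|\nabla t|$ has mean at most $2\delta^2$, so $\{|\nabla t|\le1-\delta\}$ has density at most $2\delta$. By Besicovitch's covering theorem, these points have $T$-area at most $C(\varepsilon_0)\delta$.
* The points with more than $N_0$ scales that are not flat. By Dorronsoro's theorem [10], for a $1$-Lipschitz function the number of dyadic scales with a given relative error of affine approximation has a bounded integral over any unit disc. These points thus have $T$-area at most $C(\varepsilon_0,\varepsilon)/N_0$.

Fix $\eta>0$ and a tame family of probability at least $1-\eta\alpha$. Choose $\varepsilon_0$, then $\delta$, then $K$ and $\varepsilon$ as in Lemma B.6, and finally $N_0$. We can arrange that the set $E$ of all discarded points, including those outside the core, satisfies

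$$\int_E\rho^2\le\eta. \tag{B.6}$$

*Step 3: a given point is very likely discarded.* Choose rapidly increasing large scales $L_1<\dots<L_J$ satisfying (B.5), with $\alpha J>N_0$. Fix $p\in B(0,L)$. Call $j$ *active* if the mass $m^{(j)}=L_jm(p+L_j\,\cdot)$ belongs to the tame family and $|\Psi'(m^{(j)})-\Psi'(-m^{(j)})|>\alpha$.

The latter events are independent, because the discs $B(p+3L_j,L_j)$ are far apart. Let $\mathcal A_p$ be the event that at least $\alpha J$ indices are active and that

$$\operatorname{osc}_{B(p,L_J)\cap B(0,L)}h<\delta^2r_0,\qquad r_0=2^{-N_0-2}\,\frac{\varepsilon\varepsilon_0}{200K}.$$

The law of large numbers, Markov's inequality and (T3) give $\mathbb P(\mathcal A_p^c)\le4\eta$, uniformly in $p$, if first $J$ and then $L$ are large.

Suppose $\mathcal A_p$ holds and $p\notin E$. There is a flat scale $r^*$ between $r_0$ and $\varepsilon\varepsilon_0/(200K)$. The function $h=\operatorname{Im}T+t$ oscillates by at least $\delta^2r^*$ on $B(T(p),r^*)$. So the preimage of that disc reaches distance $L_J$ from $p$. For each active $j$, Lemma B.6(1) gives

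$$r_j:=\max_{\bar B(p,L_j)}|T-T(p)|\le Kr^*.$$

By Lemma B.6(2), the dyadic scale in $[r_j,2r_j)$ is not flat.

The components of $T$ are linear combinations of $h_f$, $h_g$ and $h_{f+g}$, whose oscillations on $B(p,L_j)$ are at most $Cr_j$. By (T3) and the rapid growth of the scales, $r_i\le r_j/4$ for active $i<j$. We have found more than $N_0$ scales that are not flat, which contradicts $p\notin E$.

Thus $\mathcal A_p$ implies $p\in E$. By (B.6), Cauchy–Schwarz and Lemma B.1,

$$\|\mathbb E\rho\|_2\le\sqrt\eta+\Big(4\eta\,\mathbb E\int\rho^2\Big)^{1/2}\le C\sqrt\eta$$

for all large $L$. Since $\eta$ is arbitrary, the proof is complete. ∎

*Proof of Theorem 3.3.* By Proposition B.8 and equicontinuity, we may pass to a subsequence $m_n=m_{L_n}$ such that, for all rational radii and admissible data, the solutions in discs converge uniformly to deterministic limits. These limits are the same for $\pm m_n$ and are equivariant under Euclidean motions.

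Consider arcs $I\subset\partial\mathbb D$ centered at $i$. At each rational point, the expectation of $h_{\mathbb D}[1_I]$ increases with $|I|$. Pass to a limit by Helly's theorem, and choose a length at which all the limits are continuous. Admissible data can be placed between the indicators of nested arcs. Hence $h_{\mathbb D}[1_I]$ also has a deterministic limit $h$, the same for $\pm m_n$.

We show that $h$ is strictly monotone near $i$. Let a chord cut off a small cap whose arc lies in $I$. In the cap, compare $h_{\mathbb D}[1_I]$ with the solution for the reflected disc and arc, with the same mass. The limits are mirror images, so they agree on the chord, and the first is larger on the arc. Thus $h$ is at least as large at a point of the cap as at its mirror image. It follows that $h$ is nondecreasing, near $i$, in a cone of directions around the vertical.

If $h$ were constant on a vertical segment there, it would have a local minimum at the top of the maximal such segment. The strong maximum principle excludes this. So the monotonicity is strict in a smaller cone.

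Take the standard frames with $h_1=h_{\mathbb D}[1_I]$ and $h_2=h_{\mathbb D}[-1_I]$. Then $t_n\to0$ and $\operatorname{Im}T_n\to h$. By (A.4) and (T1), the functions $k_n-k_n(0)$ are locally bounded, so $T_n$ converges along a subsequence. Lemma B.7 applies. With positive probability, the open set $T^{-1}(V)$ therefore contains a fixed rational disc $B_0$.

On this event, Lemma A.4 identifies the limit of $h_B[\varphi]$, for each rational disc $B\Subset B_0$, as the extension of $\varphi$ that is harmonic in the coordinate $T$. Its value at the center is deterministic and invariant under rotations of $\varphi$. Admissible data determine measures on the circle, so the corresponding harmonic measure is uniform.

Hence $T$ and $T^2$ have the Euclidean mean value property in $B_0$, and $T$ is conformal there. The deterministic limits, for all sufficiently small rational radii, are thus the Euclidean harmonic extensions.

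A harmonic polynomial with $\nabla P(p)\ne0$ restricts to admissible data, up to normalization, on small circles near $p$. So, almost surely, it is a limit of solutions there. Comparison and Lemma A.3 give (a), and (T3) gives (b). The sequence homogenizes almost surely in the whole plane. Since every sequence of scales has such a subsequence, the theorem follows. ∎

## C Proofs of Theorems 4.1 and 2.1

### C.1 Proof of Theorem 4.1

Let $\mathbb D^+=\mathbb D\cap\{x>0\}$, and let $\Sigma$ be the closed vertical diameter. We work with an almost surely tame and homogenizing sequence $m_n$. We say that $d_n$ *tends to zero at $p$* if $d_n(p_n)\to0$ whenever $p_n\to p$.

**Lemma C.1.** *Let $h_n,h_n'$ be solutions in $\mathbb D^+$ that, near $p\in\Sigma$, are uniformly bounded and have continuous boundary values of uniformly bounded variation. If the boundary values of $h_n-h_n'$ tend to zero at $p$, then so does $h_n-h_n'$ itself.*

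*Proof.* Along a subsequence, the data converge continuously outside a countable set. By (a) and (b), the solutions converge, up to those boundary points, to bounded harmonic functions. Their difference tends to zero at $p$. On a small circular crosscut around $p$ whose endpoints avoid the countable set, the convergence is uniform. Apply the maximum principle to $h_n-h_n'$ inside that crosscut. ∎

*Proof of Theorem 4.1.* Let $I$ be the upper semicircle, and let $h_n=h_{\mathbb D}[1_I]$ for the mass $m_n(|x|,y)$. This function is even in $x$ and has no critical points, so it increases along $\Sigma$. We may assume that its trace converges almost surely to a random monotone function. Outside a deterministic countable set, each $z\in\Sigma\cap\mathbb D$ is almost surely a continuity point of the limit. We first show that $\operatorname{Var}h_n(z)\to0$ for such $z$.

*Step 1: noise near the line.* Use the frame $(f,g)$ of Lemma B.1 in $\mathbb D^+$, with pole $z$ and with $\chi(1)=0$. The functions $k$ and $h_g$ are continuous on the closure and can be taken to vanish on the semicircle. By symmetry, $\chi$ has constant values $\chi_\pm\in[-1,1]$ on the two parts of $\Sigma\setminus\{z\}$. Along $\Sigma$,

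$$dk=\chi\,dh_n,\qquad dh_g=(\chi^2-\Gamma^2)\,dh_n.$$

Since $h_g$ vanishes at both ends, $\int_\Sigma\Gamma^2dh_n\le1$. So $h_n$, $k$ and $h_g$ have boundary values of uniformly bounded variation, and they are uniformly bounded inside.

Let $d_n^\pm=k-k(z)-\chi_\pm(h_n-h_n(z))$. Each is a difference of two solutions, by polarization, and each vanishes on one part of $\Sigma$ and on the adjacent quarter circle. At $z$, the boundary values of both tend to zero, by the choice of $z$. By Lemma C.1, $\min(|d_n^+|,|d_n^-|)$ tends to zero at every point of $\Sigma$.

The map $(k,h_n)$ is injective on $\mathbb D^+$. The image of $\{0<x<2\delta\}$ thus has vanishing area, as $n\to\infty$ and then $\delta\to0$. By Cauchy–Schwarz and Lemma B.1, so does $\mathbb E\int_{|x|<2\delta}\rho^2$. By the Gaussian Poincaré inequality, the mean square effect on $h_n(z)$ of resampling the noise in $\{x<\delta\}$ vanishes in the same limit.

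*Step 2: noise away from the line.* Resample the noise in $\{x>\delta\}$, and let $d_n$ be the change in $h_n$. Both masses homogenize, so any limit $d$ is bounded and harmonic in $\mathbb D^+$ and vanishes on the semicircle, except possibly at $1$.

The two reflected masses agree on $\{|x|<\delta/2\}$ for large $n$. The maximum of $|d_n|$ on this region is therefore attained on $\{|x|=\delta/2\}$. It follows that $|d|$ has an interior maximum in $\mathbb D^+$, unless it vanishes. So $d=0$ and $d_n(z)\to0$.

The Efron–Stein inequality for the two blocks of noise now gives $\operatorname{Var}h_n(z)\to0$.

*Step 3: identification.* Take the standard frame for the reflected mass, with $h_1=h_{\mathbb D}[1_I]$, $h_2=h_{\mathbb D}[-1_I]$ and $k=0$ on $\Sigma$. The functions $h_1$ and $-h_2$ have the same law. By the preceding steps, their limits agree almost everywhere on $\Sigma$, and hence in $\mathbb D^+$. So $t_n\to0$ there.

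By (A.4), applied in $\mathbb D^+$, the functions $k_n$ are bounded on compact subsets of $\mathbb D$. By Lemma B.7, any limit $T$ is holomorphic in $\mathbb D^+$. By Lemma C.1, $k_n$ tends to zero at each point of $\Sigma\cap\mathbb D$. Schwarz reflection now shows that $\operatorname{Im}T$ is the harmonic extension of $1_I$ to $\mathbb D$.

The monotone traces on $\Sigma$ have continuous limits, so they converge uniformly. Therefore $T_n\to T$ and $t_n\to0$ locally uniformly in $\mathbb D$, where $T$ is a conformal map onto the strip. By Lemma A.4, the reflected masses homogenize in $\mathbb D$. Vertical translations and Theorem 3.3 complete the proof. ∎

### C.2 Proof of Theorem 2.1

Rescale the sample to $R=(0,\ell)\times(0,1)$, with mass $m_W$. It suffices to consider real data $a$. Then (2.1) asks for a spinor $f$ that is real on the bottom and right sides, is imaginary on the top, and satisfies $\operatorname{Re}f=a$ on the left. Since $\operatorname{Im}(f^2dz)$ is closed,

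$$\|a\|_2^2=\|Sa\|_2^2+\|\operatorname{Im}f(0,\cdot)\|_2^2. \tag{C.1}$$

A spinor that is real or imaginary on a side extends by Schwarz reflection. The mass extends evenly across vertical sides and oddly across horizontal ones.

Reflection in the horizontal sides turns (2.1) into a Riemann–Hilbert problem on a cylinder. It is a compact perturbation of the massless problem, which is invertible by Fourier series. If $a=0$, then $f$ vanishes on the right side by (C.1), and so everywhere by (F2). The problem is thus uniquely solvable for $a\in C_c^\infty(0,1)$, and $S$ extends to a contraction. It is compact by elliptic regularity near the right side.

*Step 1: coordinates.* Fix a sequence $W_n\to\infty$. By the proofs of Theorems 3.3 and 4.1, we may assume that the masses, extended in $x$ by repeated even reflection, homogenize almost surely. Take the standard frame on $R$, for which $f_1$ is real and $f_2$ is imaginary on $\partial R$.

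The functions $h_1$ and $h_2$ extend to bounded solutions in $\mathbb R\times(0,1)$, so they converge uniformly to $y$ and $-y$. The map $T_n$ sends $R$ onto $(0,\kappa_n)\times(0,1)$, and $\kappa_n$ is bounded by (A.4). Since $2t_n+2k_n$ is a solution, a subsequence of $k_n$ converges locally uniformly in the strip. By Lemma B.7 the limit is $x$, so $\kappa_n\to\ell$. After reflection in all four sides, the frames are flat over $\mathbb C$.

On each vertical side, $\partial_yh_1=f_1^2$. Hence

$$\phi\longmapsto f_1\cdot(\phi\circ h_1)$$

is a unitary map of $L^2(0,1)$ for each of the two sides. Let $\tilde S_n$ be the transmission operator expressed through these two maps. It has the same singular values as $S$.

*Step 2: convergence of scattering states.* Let $\|\phi_n\|_2\le1$ and $\phi_n\rightharpoonup\phi$. By density, we may assume that the corresponding data $a$ are smooth and compactly supported. Let $U_n$ and $Y_n$ be attached to the scattering solution as in (A.3).

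We can normalize so that $\operatorname{Im}Y_n=0$ on the bottom and $\operatorname{Re}Y_n=0$ on the top and right sides. On the left side,

$$\operatorname{Im}Y_n=\int_0^{h_1}\phi_n.$$

Along the vertical sides, $|d\operatorname{Im}Y_n|=|f_1\operatorname{Re}f|\,dy$ and $|d\operatorname{Re}Y_n|=|f_2\operatorname{Im}f|\,dy$. By (C.1), these traces are uniformly $\frac12$-Hölder functions of $h_1$ and $h_2$, respectively.

The function $\operatorname{Im}Y_n$ is even across the top. It therefore solves a Dirichlet problem for the linear equation (A.5) in the doubled rectangle. In the coordinate $T_n$, its data converge uniformly along a subsequence. Harmonic polynomials are dense in the continuous functions on the boundary of a rectangle, and by Lemma A.4(2) they are limits of solutions of (A.5). The maximum principle shows that $\operatorname{Im}Y_n$ converges uniformly up to the boundary. The same holds for $\operatorname{Re}Y_n$, using $h_2$ and reflection across the bottom.

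By Lemma A.4(1), the limit $Y$ is holomorphic. After reflection, the same lemma gives $U_n\to Y'$ uniformly on the closed right side. There $\tilde S_n\phi_n=u_1\circ h_1^{-1}$, so $\tilde S_n\phi_n\to Y'(\ell+i\,\cdot)$ uniformly.

*Step 3: the limit operator.* The boundary conditions determine $Y$ from $\phi$. Let $q_j=\pi(j+\frac12)$. For $\phi=\cos q_jy$, they give

$$Y'(z)=\frac{\cosh q_j(z-\ell)}{\cosh q_j\ell}.$$

Hence $\tilde S_n\phi_n\to S_0\phi$ uniformly, where $S_0$ multiplies $\cos q_jy$ by $1/\cosh q_j\ell$. The sequence $\phi_n$ was arbitrary, and $S_0$ is compact from $L^2$ to $L^\infty$. Therefore

$$\|\tilde S_n-S_0\|_{\mathrm{HS}}\le\|\tilde S_n-S_0\|_{L^2\to L^\infty}\longrightarrow0.$$

It follows that $\tilde S_n^*\tilde S_n\to S_0^2$ in trace norm, so the eigenvalue sequences converge in $\ell^1$. Every sequence $W_n\to\infty$ has a subsequence with a realization for which this holds almost surely. This proves the convergence in probability. ∎
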